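\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bK}{\overline{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Galois orbits of periodic points]{Galois orbits of periodic points for rational maps over function fields}
\author{Claude}
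\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve in characteristic $0$, and let $f\in K(z)$ be any rational map of degree $d\ge 2$ which is neither isotrivial nor a Latt\`es map. We prove that the periodic points of $f$ of degree at most $D$ form only $O((\log D)^C)$ Galois orbits. In particular, the number of irreducible components of the $n$-th dynatomic curve grows at most polynomially in $n$. If $f$ has no symmetries, we prove that every point of minimum period $n$ has degree at least $d^n/(Cn^C)$, which is optimal up to the polynomial factor. As an application, we obtain the same bounds for every non-Latt\`es map with transcendental moduli over a finitely generated field of characteristic $0$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $k$ is an algebraically closed field of characteristic $0$, $K$ is the function field of a curve over $k$, and $f\in K(z)$ is a rational map of degree $d\ge 2$, with $n$-th iterate $f^n$. The \emph{degree} of a point $x\in\bP^1(\bK)$ is $[K(x):K]$, that is, the size of its Galois orbit. We call $f$ \emph{isotrivial} if it is conjugate over $\bK$ to an element of $k(z)$, and a \emph{Latt\`es map} if it is a quotient of a self-map of an elliptic curve. The \emph{degree} of a curve in $\bP^1\times\bP^1$ is the larger entry of its bidegree. We record the symmetries of $f$ as follows.

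\begin{defi}
A \emph{periodic curve} of $f$ is an irreducible curve $Z\subset\bP^1\times\bP^1$ over $\bK$ which dominates both factors and satisfies $(f^n,f^n)(Z)=Z$ for some $n\ge1$. We say that $f$ is \emph{asymmetric} if its only periodic curves are the graphs of the maps $f^s$, $s\ge 0$, and their transposes.
\end{defi}

A point of period $n$ has degree at most $d^n+1$. By analogy with the torsion points of a non-isotrivial elliptic curve, one expects the truth to be close to this bound. The problem is to decide how far the dynatomic curves of a family of rational maps are from being irreducible; see \cite[Sections 6, 9 and 10]{survey} for this circle of questions. For $z^d+t$ they are irreducible, by work of Bousch \cite{Bousch}, Lau--Schleicher \cite{LS} and Morton \cite{Morton}, and Morton also treats certain other families of polynomials. On the other hand, Manes \cite{Manes} showed that automorphisms can make them reducible.

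Much less is known for an arbitrary family. Ji and Xie \cite{JX} recently proved that the gonality of dynatomic curves tends to infinity in every non-isotrivial one-parameter family, extending the theorem of Doyle--Poonen \cite{DP} for $z^d+t$. It follows that the degrees of the periodic points tend to infinity, but with no rate. In the arithmetic setting, Yap \cite{Yap} and Yap--Dinh \cite{YD} obtained exponential lower bounds for the degree of the field generated by all points of period $n$. As far as we know, no subexponential bound was available for the number of components in an arbitrary non-Latt\`es family. We prove a polynomial bound, and for asymmetric maps we determine the degree of \emph{every} periodic point up to a polynomial factor.

\begin{thm}\label{main}
Assume that $f$ is neither isotrivial nor a Latt\`es map. There is a constant $C$, depending only on $K$ and $f$, with the following properties.
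\begin{enumerate}
\item For every $D\ge 3$, the periodic points of $f$ of degree at most $D$ form at most $C(\log D)^C$ Galois orbits. In particular, for every $n\ge1$ the numerator of $f^n(z)-z$ has at most $Cn^C$ distinct irreducible factors over $K$.
\item If $f$ is asymmetric, then every point $x$ of minimum period $n$ satisfies
\[ [K(x):K]\ge \frac{d^n}{Cn^C}. \]
\end{enumerate}
\end{thm}

None of the hypotheses can be dropped.

\begin{remark}
An isotrivial map has infinitely many periodic points of bounded degree. A non-isotrivial Latt\`es map is induced by a map $P\mapsto aP+P_0$ with $a\in\Z$ and $2P_0=0$. For each $m$ prime to $2a$, the points of order $m$, translated by a suitable $2$-torsion point, give periodic points of degree $O(m^2)$. This yields $\gg\sqrt D$ Galois orbits of degree at most $D$. Hence the first assertion in (1) \emph{characterizes} the maps which are neither isotrivial nor Latt\`es.
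\end{remark}

\begin{remark}
If $f(z)=z^3+tz$ and $m$ is a power of $2$, then the nonzero solutions of $f^m(x)=-x$ have minimum period $2m$ and degree at most $3^m$. So (2) needs a hypothesis on symmetries. By the results recalled in Section~\ref{sect:curves}, $f$ is asymmetric if it is not a generalized Latt\`es map in the sense of Pakovich and every map commuting with an iterate of $f$ is itself an iterate of $f$.
\end{remark}

Both parts of Theorem~\ref{main} come from the next result. It says that a periodic point of degree $D$ always satisfies a dynamical equation of degree close to $D$.

\begin{thm}\label{relation}
Assume that $f$ is neither isotrivial nor a Latt\`es map. There is a constant $C$ such that for every periodic point $x$ of degree $D\ge C$, there are a periodic curve $Z$ and an integer $p$ with
\[ (x,f^p(x))\in Z,\qquad \deg Z\le(\log D)^C,\qquad |p-\log_dD|\le C\log\log D. \]
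\end{thm}

The proof compares two facts about the conjugates of $x$ at a typical complex parameter. A Liouville inequality shows that few conjugates can have nearly the same orbit for $\log_dD$ consecutive steps. Monodromy produces many such conjugates. Indeed, a small loop around a parameter at which $f^j(x)$ meets a critical value changes $f^{j-1}(x)$ and hardly changes the later iterates, unless one of them also passes close to a critical point. We show that such coincidences are rare unless two iterates of $x$ lie on a curve of small degree. We then follow this curve around the cycle and find that it is periodic. Ji and Xie \cite{JX} also combine arithmetic equidistribution with bifurcation, in a qualitative way. The other techniques that we borrow are credited where they are used.

The paper is organized as follows. Section~\ref{sect:applications} contains some consequences of Theorem~\ref{main}, and Section~\ref{sect:prelim} collects the background that we need. We prove Theorem~\ref{relation} in Section~\ref{sect:proof}, and we deduce the remaining results in Section~\ref{sect:deduce}. In Section~\ref{sect:future} we list what is left open.

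\section{Applications}\label{sect:applications}

Theorem~\ref{main} extends to all non-Latt\`es maps with transcendental moduli.

\begin{thm}\label{fg}
Let $F/F_0$ be a finitely generated extension of fields of characteristic $0$. Let $f\in F(z)$ have degree $d\ge2$. Assume that $f$ is not a Latt\`es map and is not conjugate over $\overline F$ to an element of $\overline{F_0}(z)$. Then both parts of Theorem~\ref{main} hold with $F$ in place of $K$.
\end{thm}

The case $F_0=\Q$ covers every non-Latt\`es complex rational map outside countably many conjugacy classes, over any finitely generated field of definition. The case $F_0=\bC$ gives a statement about families with any number of parameters.

\begin{cor}\label{families}
Let $(f_t)_{t\in X}$ be an algebraic family of rational maps of degree $d\ge2$ over an irreducible complex variety $X$. Assume that its members are not all conjugate and that its generic member is not a Latt\`es map. Then there is a constant $C$ such that for all $n\ge1$, the variety $\{(t,z)\in X\times\bP^1: f_t^n(z)=z\}$ has at most $Cn^C$ irreducible components.
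\end{cor}

We also obtain a nearly sharp Northcott theorem for periodic points.

\begin{cor}\label{count}
Let $f$ be as in Theorem~\ref{main}. There is a constant $C$ such that for all $D\ge C$, the number of periodic points of degree at most $D$ lies between $D/C$ and $CD(\log D)^C$.
\end{cor}

\section{Preliminaries}\label{sect:prelim}

From now on $f$ is neither isotrivial nor a Latt\`es map. Theorems~\ref{main} and \ref{relation} follow from the same statements over a finite extension of $K$, so we assume that the critical points of $f$ are $K$-rational.

Choose a finitely generated field $k_0\subset k$ and a smooth affine curve $\Lambda$ over $k_0$ such that $K=k(\Lambda)$ and such that $f$ and its critical points are defined over $K_0=k_0(\Lambda)$. The periodic points have the same Galois orbits over $K$ as over $\overline{k_0}(\Lambda)$, so we assume that $k=\overline{k_0}$. Fix a homogeneous lift $\tilde f$ of $f$ over $K_0$ and a nonconstant function $u\in K_0$. After shrinking $\Lambda$, the coefficients of $\tilde f$ are regular, its resultant is a unit, distinct critical points remain distinct at every parameter, and $u:\Lambda\to\mathbb A^1$ is \'etale.

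\subsection{Periodic curves and points of bounded degree}\label{sect:curves}

\begin{lemma}\label{curves}
For $N\ge2$, the map $f$ has $O(\log N)$ periodic curves of degree at most $N$.
\end{lemma}

\begin{proof}
Embed $\bK$ in $\bC$. The map $f$ is non-special, that is, it is not conjugate to a power map, to $\pm$ a Chebyshev polynomial, or to a Latt\`es map. Pakovich proved that there are then rational maps $\theta$ and $g$ with $f\circ\theta=\theta\circ g$, where $g$ is not a generalized Latt\`es map and in particular is non-special. He also proved that every periodic curve of $f$ is parametrized by a pair $(\theta\circ U_1,\theta\circ U_2)$ in which $U_1$ and $U_2$ commute with iterates of $g$. See \cite[Lemma 4.4, Theorems 4.10 and 4.14]{Pak1} and \cite[Section 2]{Pak2}.

By Beaumont \cite[Theorem 1.3]{Beaumont}, there are finitely many maps $X_i$ such that every map commuting with an iterate of $g$ has the form $X_i\circ g^n$. So every periodic curve is parametrized by some $(\theta\circ X_i\circ g^n,\theta\circ X_j)$, up to transposition. The ratio of the entries of its bidegree is then $\gg d^n$, and the lemma follows.
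\end{proof}

Ji and Xie \cite[Theorem 1.2]{JX} proved that in a complex one-parameter family which is neither isotrivial nor Latt\`es, the gonality tends to infinity along any sequence of distinct irreducible curves of periodic points. A cover of $\Lambda$ of bounded degree has bounded gonality, so we obtain the following.

\begin{lemma}\label{finite}
The map $f$ has only finitely many periodic points of any given degree.
\end{lemma}

\subsection{A transverse parameter}\label{sect:disc}

In the rest of this section we fix an embedding $k\hookrightarrow\bC$. We thus have a family of maps $f_t$, for $t\in\Lambda(\bC)$. The next lemma is well known; compare \cite{Dujardin}.

\begin{lemma}\label{start}
There are a critical point $c$ with critical value $v=f(c)$, a parameter $t_*$, an integer $n_*\ge0$, and a repelling periodic point $z_*(t)$ defined near $t_*$, such that $f_t^{n_*}(v(t))-z_*(t)$ has a simple zero at $t_*$ (in a local chart) and $f_{t_*}^{n_*}$ is unramified at $v(t_*)$.
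\end{lemma}

\begin{proof}
By McMullen \cite{McMullen}, a stable algebraic family is isotrivial or Latt\`es. So for some critical point $c$, the functions $f_t^n(c(t))$ fail to be a normal family at some parameter $t_1$. By Zalcman's lemma, suitable rescalings of them at points tending to $t_1$ converge to a nonconstant meromorphic function on $\bC$. By Nevanlinna's second main theorem, this function takes one of any five repelling periodic points of $f_{t_1}$ with multiplicity one. Hurwitz's theorem then gives a simple zero $t_*$ of some $f_t^n(c(t))-z_*(t)$.

Let $c'(t_*)=f_{t_*}^m(c(t_*))$ be the last critical point in the orbit of $c(t_*)$. Then $f_t^{m+1}(c(t))$ and $f_t(c'(t))$ agree to first order at $t_*$, so we may replace $c$ by $c'$.
\end{proof}

We use the spherical metric $|dz|/(1+|z|^2)$ on $\bP^1(\bC)$. We write $B(z,r)$ for its balls and $\phi^\#$ for the norm of the derivative of a map $\phi$. Discs of parameters are written $\bD(t,r)$.

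Fix a small disc $\Lambda_0\Subset\Lambda(\bC)$ centered at $t_*$, with coordinate $t=u-u(t_*)$. We choose $\Lambda_0$, a small ball $V$ around $v(0)$, and a ball $B_*$ around $z_*(0)$ so that the following hold for $t\in\overline{\Lambda_0}$. We regard $V$ as a disc in $\bC$.
\begin{enumerate}
\item[(T1)] We have $v(t)\in V$, and $c(t)$ is the only critical point in the component $W_t$ of $f_t^{-1}(V)$ which contains it.
\item[(T2)] The return map of $z_*(t)$ has an inverse branch $B_*\to B_*$ which fixes $z_*(t)$ and is a uniform contraction.
\item[(T3)] The map $f_t^{n_*}$ has an inverse branch $B_*\to V$, holomorphic in $t$. The image of $z_*(t)$ under this branch meets $v(t)$ only at $t=0$, and does so transversally.
\end{enumerate}
Below, $C$ and $\eta$ denote large and small positive constants which depend only on these data. They may change from line to line.

\subsection{Green functions and inverse branches}

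We refer to \cite{DS} for the following standard facts. Let $G_t=\lim d^{-n}\log\|\tilde f_t^n\|$ on $\bC^2\setminus\{0\}$, and let $U_t=G_t-\log\|\cdot\|$. The functions $U_t$ on $\bP^1(\bC)$ are bounded and $\alpha$-H\"older for some $\alpha\in(0,1)$, uniformly in $t\in\Lambda_0$. The equilibrium measure is $\mu_t=\omega+dd^cU_t$, where $\omega$ is the spherical probability measure. It is invariant, it depends continuously on $t$, and it satisfies $f_t^*\mu_t=d\cdot\mu_t$ and $\mu_t(B(z,r))\le Cr^\alpha$. Let
\[ g_t(z,w)=-\log[z,w]+U_t(z)+U_t(w)+\mathrm{const}(t), \]
where $[z,w]$ is the chordal distance and the constant is chosen so that $\int g_t(z,\cdot)\,d\mu_t=0$.

Fix a large $M\ge 3d$ such that the first and second derivatives of $f_t^\ell(z)$ in $(t,z)$ are bounded by $M^\ell$ for all $\ell\ge1$. We say that $z$ is \emph{$\ell$-good} at $t$ if $(f_t^\ell)^\#(z)\ge d^{\ell/4}$. We only use this notion for large $\ell$. If $z$ is $\ell$-good at $t_0$ and $|t-t_0|\le M^{-2\ell}$, then Taylor's formula gives
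\begin{equation}\label{expand}
\dist(f_t^\ell(w),f_t^\ell(w'))\ge d^{\ell/5}\dist(w,w')\quad\text{for } w,w'\in \overline{B(z,M^{-2\ell})}.
\end{equation}

The next lemma uses the area argument of Lyubich \cite{Lyubich} and Briend--Duval \cite{BD}.

\begin{lemma}\label{good}
For $t\in\Lambda_0$ we have $\mu_t\{z:(f_t^\ell)^\#(z)\le 3d^{\ell/4}\}\le Ce^{-\eta\ell}$.
\end{lemma}

\begin{proof}
The measure in question is $d^{-\ell}\int n(w)\,d\mu_t(w)$, where $n(w)$ counts the points of $f_t^{-\ell}(w)$ in this set. Put $s=d^{-\ell/8}$, and consider the components of $f_t^{-\ell}(B(w,s))$. A component of degree one which contains such a point has area at least $s^2d^{-\ell/2}/C$. So there are at most $Cd^{3\ell/4}$ of these. The degree of any other component is at most twice the number of critical points of $f_t^\ell$ in it. Each of the $2d^\ell-2$ critical points is counted only for $w$ in a set of measure at most $Cs^\alpha$.
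\end{proof}

\begin{lemma}\label{branch}
Let $\rho=M^{-4\ell}$. Suppose that $z_i=f_{t_0}^{i\ell}(z_0)$ is $\ell$-good at $t_0$ for $0\le i<Q$. Then there is a holomorphic map
\[ h:(\bD(t_0,\rho^2)\cap\Lambda_0)\times B(z_Q,2\rho)\to B(z_0,\rho) \]
with $f_t^{Q\ell}(h(t,\zeta))=\zeta$ and $h(t_0,z_Q)=z_0$. It is $d^{-Q\ell/5}$-Lipschitz in $\zeta$.
\end{lemma}

\begin{proof}
By \eqref{expand}, $f_t^\ell$ is injective on $B(z_i,\rho)$, and the image contains $B(f_t^\ell(z_i),3\rho)\supset B(z_{i+1},2\rho)$. Compose the resulting inverse branches.
\end{proof}

The last lemma of this section adapts the regularization of Favre and Rivera-Letelier \cite{FRL} to radii chosen by the dynamics.

\begin{lemma}\label{energy}
Let $z_1,\dots,z_D$ be distinct points and let $n\ge 0$. Let $0<\varrho_a\le1/10$ be such that $f_t^n(B(z_a,\varrho_a))$ has diameter at most $1/10$. Let $\lambda_a$ be the uniform probability measure on $\partial B(z_a,\varrho_a)$, and put $\lambda=\sum\lambda_a$. Let $\Pi$ be the number of pairs $a\ne b$ with $\dist(z_a,z_b)\le\varrho_a/2$. Then
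\[ 0\le\iint g_t\,d\lambda\,d\lambda\le\sum_{a\ne b}g_t(z_a,z_b)-\eta\Pi+C\sum_a\log\frac1{\varrho_a}+CD^2d^{-n}. \]
\end{lemma}

\begin{proof}
The double integral is the logarithmic energy of the measure $\lambda-D\mu_t$ of mass zero, so it is nonnegative.

In a unitary chart centered at $z_a$ we have $G_t(z,1)=d^{-n}G_t(\tilde f_t^n(z,1))$. By the hypothesis on $\varrho_a$, this differs by $O(d^{-n})$ from a harmonic function on $B(z_a,\varrho_a)$. So Jensen's formula gives
\[ \int g_t(\cdot,w)\,d\lambda_a\le g_t(z_a,w)+Cd^{-n} \]
for all $w$, with an additional term $-\eta$ on the right when $\dist(z_a,w)\le\varrho_a/2$. For $a\ne b$, apply this first to $\lambda_b$ and then to $\lambda_a$. Each diagonal term is at most $C\log(1/\varrho_a)$.
\end{proof}

\section{Proof of Theorem~\ref{relation}}\label{sect:proof}

For a periodic point $x$ of degree $D$, we write $x_i=f^i(x)$ and $L=\lceil\log_dD\rceil$. All the $x_i$ generate the same field over $K$. Most of this section is devoted to the following statement.

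\begin{prop}\label{key}
There is a constant $A$ with the following property. If $x$ is a periodic point of sufficiently large degree, then there are integers $0\le a<b\le L+A\log L$ with $b-a\ge\sqrt L$, such that $(x_a,x_b)$ lies on a curve defined over $K$ of degree at most $L^A$.
\end{prop}

Suppose that this is false. Then for each integer $\nu\ge1$, there is a periodic point $x=x^{(\nu)}$ for which the conclusion fails with $A=\nu$, and for which $L\ge3$ and $\nu\log L\le\sqrt L$. We fix such a sequence until the end of Section~\ref{sect:cluster}, and we omit $\nu$ from the notation. All assertions are for $\nu$ large. A quantity is \emph{negligible} if it is $O(L^{-A})$ for every fixed $A$. A pair $(a,b)$ is \emph{admissible} if $0\le a<b\le L+\nu\log L$ and $b-a\ge\sqrt L$.

\subsection{A Liouville inequality}

We use dynamical bases as in Baker \cite{Baker}. For each $N\ge2$, the space of binary forms of degree $N-1$ over $K_0$ has a basis $e_1,\dots,e_N$ in which every element is a product of $O(\log N)$ coordinates of iterates $\tilde f^n$, $n\ge0$. For $N<d$ take the monomials. Otherwise write $N=dN'+r$ with $0\le r<d$. The bundle $f_*\mathcal O(d+r-1)$ is a sum of line bundles of nonnegative degree, because $H^1(\mathcal O(r-1))=0$. So our space is spanned by the products of monomials of degree $d+r-1$ with forms $e\circ\tilde f$, where $\deg e=N'-1$. We conclude by induction.

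Each periodic point $y$ has a lift $\tilde y\in\bK^2$ which is periodic for $\tilde f$, and it is unique up to a root of unity. Let $\Omega$ be the Galois orbit of $x$ over $K$. We attach to $x$ the following nonzero determinants $\Theta$, each with a \emph{size} $S(\Theta)$.
\begin{enumerate}
\item For $0\le i\le2L$, take $N=D$ and $\Theta=\det(e_m(\tilde y_i))$, with rows indexed by $m$ and columns by $y\in \Omega$. Its size is $\lceil D\log D\rceil$.
\item For admissible $(a,b)$, take $N=L^\nu$. By our assumption and Galois descent, no nonzero form of bidegree $(N-1,N-1)$ vanishes at all the points $(y_a,y_b)$, $y\in \Omega$. So we can choose $N^2$ elements $y\in \Omega$ for which $\Theta=\det(e_m(\tilde y_a)e_{m'}(\tilde y_b))$ is nonzero. Its size is $\lceil N^2\log N\rceil$.
\end{enumerate}

Given an embedding $k\hookrightarrow\bC$, all but countably many $t\in\Lambda(\bC)$ define an embedding of $K$ in $\bC$. We extend it to $\bK$ and write it as $\Theta\mapsto\Theta(t)$. The next lemma is an elementary substitute for the heights of Moriwaki \cite{Moriwaki}.

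\begin{lemma}\label{liouville}
We can choose an embedding $k\hookrightarrow\bC$, a disc $\Lambda_0$ as in Section~\ref{sect:disc}, and a conjugate over $K_0$ to replace each $x^{(\nu)}$, so that all the determinants satisfy
\[ \int_{\Lambda_0}\int_{\Gal(\bK/K)}\log^+\frac1{|(\sigma\Theta)(t)|}\,d\sigma\,dA(t)\le L^4S(\Theta). \]
Here $d\sigma$ is the Haar probability measure and $dA$ is the area measure.
\end{lemma}

\begin{proof}
Let $s=(s_1,\dots,s_r)$ be a transcendence basis of $k_0$ over $\Q$. For an absolute value on $\bK$, let $H$ be the maximum of $1$ and the absolute values of the coefficients of $\tilde f$ and of its inverse resultant. The resultant identity gives $\|\tilde y\|^d\le CH^C\|\tilde f(\tilde y)\|$. Applying this to the largest element of a cycle, we get $\|\tilde y\|\le CH^C$ for all periodic lifts. The same holds for every valuation, without the factor $C$.

Hence there is a nonzero $\Delta\in\Z[s,u]$ such that the coordinates of every $\Delta\tilde y$ are integral over $\Z[s,u]$, and are bounded by $(2+\|(s,u)\|)^C$ in every complex embedding. So for a fixed integer $C_1$, the element $\Theta'=\Delta^{C_1S(\Theta)}\Theta$ is integral over $\Z[s,u]$, and it is bounded by $(2+\|(s,u)\|)^{CS(\Theta)}$ in every complex embedding.

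Let $m$ be the degree of $\Theta'$ over $\Q(s,u)$, and let $P\in\Z[s,u]\setminus\{0\}$ be its norm. The function $\psi_\Theta=\log|P|/(mS(\Theta))$ is plurisubharmonic on $\bC^{r+1}$ and is at most $C\log(2+\|\cdot\|)$. Its maximum on the closed unit polydisc is nonnegative, since $P$ has integer coefficients. Such functions form a bounded set in $L^1_{\rm loc}$. There are $O(L^2)$ determinants for each $\nu$, and $L\ge\nu^2$. Therefore $\sum_\nu L^{-3}\sum_\Theta|\psi_\Theta|$ is locally integrable. By Fubini's theorem, we can give $s$ algebraically independent complex values for which this sum is locally integrable in $u$. Extend this choice to an embedding of $k$, and then choose $\Lambda_0$.

At $t\in\Lambda_0$, the numbers $\log|(\sigma\Theta')(t)|/S(\Theta)$ for $\sigma\in\Gal(\bK/\Q(s,u))$ are at most $C$, and their mean is $\psi_\Theta(s,u(t))$. So the mean of their negative parts is at most $|\psi_\Theta|+C$. Since $[K_0:\Q(s,u)]$ is finite, we obtain
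\[ \int_{\Gal(\bK/K_0)}\sum_\Theta\frac1{S(\Theta)}\int_{\Lambda_0}\int_{\Gal(\bK/K)}\log^+\frac1{|(\sigma\sigma_0\Theta)(t)|}\,d\sigma\,dA\,d\sigma_0=O(L^3). \]
Choose $\sigma_0$ for which the integrand is at most its mean. Then replace $x$ by $\sigma_0x$ and each $\Theta$ by $\sigma_0\Theta$.
\end{proof}

We fix these choices. Let $\Gamma$ be the compact Riemann surface defined by $K(x)$. It has degree $D$ over the completion of $\Lambda$. Outside a finite set of parameters, the conjugates of $x$ give $D$ distinct local holomorphic functions $y(t)$, which we call \emph{sheets}. We put $y_i(t)=f_t^i(y(t))$, and we write $\av{\,\cdot\,}$ for the average over the sheets above $t$.

Periodic points have bounded Weil height \cite{CS}, so each $x_i:\Gamma\to\bP^1$ has degree at most $CD$. Thus
\begin{equation}\label{area}
\int_{\Lambda_0}\av{(y_i^\#)^2}dA\le C\qquad\text{for all } i.
\end{equation}

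\subsection{Equidistribution}

Let $\|\phi\|$ denote the sum of the supremum norm and the Lipschitz constant of $\phi$. Part (2) of the next lemma follows the variational method of Yuan \cite{Yuan} and Berman--Boucksom--Witt Nystr\"om \cite{BBW}. Yap \cite{Yap} proved a quantitative theorem of this type over number fields.

\begin{lemma}\label{equi}
There are functions $\epsilon_1,\epsilon_2\ge0$ on $\Lambda_0$, with $\int\epsilon_1\,dA\le D^{-1/3}$ and $\int\epsilon_2\,dA$ negligible, such that the following hold for almost all $t$ and all Lipschitz functions $\phi$.
\begin{enumerate}
\item For $0\le i\le2L$, we have $|\av{\phi(y_i)}-\int\phi\,d\mu_t|\le\|\phi\|\epsilon_1(t)$.
\item For admissible $(a,b)$, we have $|\av{\phi(y_a,y_b)}-\int\phi\,d(\mu_t\otimes\mu_t)|\le\|\phi\|\epsilon_2(t)$.
\end{enumerate}
Moreover, for $0\le i\le2L$ the energy $\cE_i(t)=\sum_{y\ne y'}g_t(y_i,y_i')$ satisfies
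\begin{equation}\label{smallenergy}
\int_{\Lambda_0}\max(\cE_i,0)\,dA\le CDL^5.
\end{equation}
\end{lemma}

\begin{proof}
Give a form $e$ of degree $N-1$ the pointwise norm $|e|\exp(-(N-1)G_t)$. The coordinates of all the $\tilde f_t^n$ have norm at most $C$, so our basis elements have norm at most $N^C$. Note also that $G_t(\tilde y)=0$.

(1) By Vandermonde's formula, the logarithm of the norm of $\det(e_m(z_a))$ is $\kappa(t)-\frac12\sum_{a\ne b}g_t(z_a,z_b)$, with $\kappa(t)$ independent of $z_1,\dots,z_D$. It is at most $CD\log D$ everywhere. Integrating against $\mu_t^{\otimes D}$ gives $\kappa(t)\le CD\log D$. So $\cE_i(t)\le CD\log D-2\log|\Theta(t)|$, and Lemma~\ref{liouville} gives \eqref{smallenergy}.

Now apply Lemma~\ref{energy} to the points $y_i(t)$, with $n=L$ and all radii equal to $M^{-2L}$. The energy of $\lambda-D\mu_t$ is at most $\cE_i(t)+CDL$. By the Cauchy--Schwarz inequality for the Dirichlet form, the difference in (1) is at most
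\[ C\|\phi\|\left(M^{-2L}+D^{-1}(\cE_i(t)+CDL)^{1/2}\right). \]
Sum these bounds over $i$ and use \eqref{smallenergy}.

(2) Here $N=L^\nu$. Put $\delta=N^{-\kappa}$ and $\theta=\delta^{2/\alpha}$, where $\kappa>0$ is a small constant. Smooth $U_t$ by averaging over rotations of size $\theta$. This gives a function $U'$ with $|U'-U_t|\le C\delta^2$ and $\|U'\|_{C^3}\le C\theta^{-3}$, such that $\mu'=\omega+dd^cU'$ is a probability measure.

Suppose first that $\|\phi\|_{C^3}\le1$. For $0\le\tau\le\delta$, give $\mathcal O(N-1,N-1)$ the Fubini--Study norm multiplied by
\[ \exp\bigl(-(N-1)(U'(z)+U'(w)+\tau\phi(z,w))\bigr). \]
Consider the corresponding inner product on sections, with respect to $\omega\otimes\omega$. Let $\mathcal G(\tau)$ be the Gram determinant of the basis $e_m\otimes e_{m'}$, and let $b_\tau$ be the sum of the squared pointwise norms of an orthonormal basis. We claim that
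\begin{equation}\label{bergman}
b_\tau\,\omega\otimes\omega\le(1+C\delta)N^2\,(\mu'+C\delta\omega)\otimes(\mu'+C\delta\omega).
\end{equation}
Indeed, take local coordinates $\xi$ at a point. In a suitable holomorphic frame, the weight on $\mathcal O(1,1)$ vanishes at $\xi=0$ and is at most $q(\xi)+C\theta^{-3}|\xi|^3$. Here $q\ge\delta|\xi|^2$ is the Hermitian form given by $\mu'+C\delta\omega$ on each factor. On the ellipsoid $\{q\le N^{-4/5}\}$, the cubic term is at most $\delta/N$ if $\kappa$ is small. The sub-mean inequality for the measure $e^{-2(N-1)q}$ on this ellipsoid gives \eqref{bergman}.

The left side of \eqref{bergman} has mass $N^2$. After division by $N^2$, it is therefore within $C\delta$ of $\mu'\otimes\mu'$ in total variation. Put $I=\int\phi\,d(\mu_t\otimes\mu_t)$. Since $(\log\mathcal G)'(\tau)=-2(N-1)\int\phi\, b_\tau\,\omega\otimes\omega$, we get
\[ \log\mathcal G(\delta)\le\log\mathcal G(0)-2(N-1)N^2\delta(I-C\delta). \]
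Also $\log\mathcal G(0)\le CN^2(\log N+N\delta^2)$. By Hadamard's inequality, the squared norm for $\tau=\delta$ of the determinant at any $N^2$ points is at most $\mathcal G(\delta)(\sup b_\delta)^{N^2}$, and $\sup b_\delta\le N^C$.

Apply this to the $N^2$ points which define $\sigma\Theta$, and let $I_\sigma$ be the mean of $\phi$ over them. We obtain
\[ I-I_\sigma\le C\delta+\frac C{N\delta}\left(\log N+\frac1{N^2}\log^+\frac1{|(\sigma\Theta)(t)|}\right). \]
The mean of $I_\sigma$ over $\sigma\in\Gal(\bK/K)$ is $\av{\phi(y_a,y_b)}$, because the action on $\Omega$ is transitive. Let $\epsilon(t)$ be the mean of the right side. Its integral is negligible by Lemma~\ref{liouville}. The same bound holds for $-\phi$. Smoothing a Lipschitz function at scale $\epsilon^{1/3}$ gives (2) with error $C\|\phi\|\epsilon(t)^{1/3}$. Finally, sum over the admissible pairs.
\end{proof}

\subsection{The motion of the sheets}

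A \emph{tube} of depth $n$ is a holomorphic map $h:\bD\times B(w,\rho)\to\bP^1$ with $f_t^n(h(t,\zeta))=\zeta$, where $\bD\subset\Lambda_0$ is a disc. Its \emph{core} at $t$ is $\cU_t=h(t,B(w,\rho/2))$. In the next lemma, the implied constants in the hypotheses affect only how large $\nu$ has to be. They do not affect $C$ and $\eta$.

\begin{lemma}\label{motion}
Consider a tube with $n=O(\log L)$ and $\rho\ge L^{-O(1)}$, and a disc $\bD'\subset\bD$ of radius $r\ge L^{-O(1)}$. Let $j\ge0$ and $j+n\le i\le L+\nu\log L$, and let $\ell=O(\log L)$. Then
\begin{align}
\int_{\bD'}\av{\one[y_j\in\cU_t]\,\one[y_i\text{ is not $\ell$-good}]}dA&\le Cd^{-n}r^2e^{-\eta\ell},\label{condgood}\\
\int_{\bD'}\av{\one[y_j\in\cU_t]\,y_i^\#}dA&\le Cd^{-n}r^{1+\eta}.\label{condspeed}
\end{align}
\end{lemma}

\begin{proof}
Let $\phi_t\ge0$ satisfy $\|\phi_t\|\le L^{O(1)}$. We first show that
\begin{equation}\label{indep}
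\av{\one[y_j\in\cU_t]\,\phi_t(y_i)}\le d^{-n}\int\phi_t\,d\mu_t
\end{equation}
up to an error with negligible integral. Choose a function $0\le\psi\le1$ which equals $1$ on $\cU_t$, is supported in $h(t,B(w,\rho))$, and has $\|\psi\|\le CM^n/\rho$. If $i-j\ge\sqrt L$, use Lemma~\ref{equi}(2) and $\int\psi\,d\mu_t\le d^{-n}$. Otherwise, apply Lemma~\ref{equi}(1) to $\psi\cdot(\phi_t\circ f_t^{i-j})$. This function has norm at most $L^{O(1)}M^{\sqrt L}$, and its integral is at most $d^{-n}\int\phi_t\circ f_t^{i-j-n}\,d\mu_t=d^{-n}\int\phi_t\,d\mu_t$.

Now \eqref{condgood} follows from \eqref{indep} and Lemma~\ref{good}, with $\phi_t$ a cutoff function of $(f_t^\ell)^\#$. In the same way, Lemma~\ref{equi}(1) shows that for all $i\le 2L$ and all $\ell$,
\begin{equation}\label{uncond}
\av{\one[(f_t^\ell)^\#(y_i)\le 2d^{\ell/4}]}\le Ce^{-\eta\ell}+CM^\ell\epsilon_1(t).
\end{equation}

Next we prove that
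\begin{equation}\label{speed}
\int_{\bD'}\av{y_i^\#}dA\le Cr^{1+\eta}.
\end{equation}
By \eqref{area} we may assume that $r$ is small. Differentiating $y_{i+b}=f_t^b(y_i)$ gives
\begin{equation}\label{chain}
\left|y_i^\#-\frac{|\partial_tf_t^b|(y_i)}{(f_t^b)^\#(y_i)}\right|\le\frac{y_{i+b}^\#}{(f_t^b)^\#(y_i)},
\end{equation}
where $|\partial_tf_t^b|$ is measured in the spherical metric. Take $b$ maximal with $M^b\le r^{-1/2}$, and take $m\le C$ with $d^{-mb/4}\le r$. If $y_i,y_{i+b},\dots,y_{i+(m-1)b}$ are all $b$-good, then $y_i^\#\le 2r^{-1/2}+ry^\#_{i+mb}$. By \eqref{area}, these sheets contribute at most $Cr^{3/2}$. By \eqref{uncond}, the remaining pairs $(t,y)$ have measure at most $Cr^2e^{-\eta b}$. By \eqref{area} and the Cauchy--Schwarz inequality, they contribute at most $Cre^{-\eta b/2}$. This proves \eqref{speed}.

Finally, take $b=\lceil A\log L\rceil$ with $A$ a large constant. Let $\phi_t$ be $|\partial_tf_t^b|/(f_t^b)^\#$, multiplied by a cutoff which is $1$ where $(f_t^b)^\#\ge d^{b/4}$ and is $0$ where $(f_t^b)^\#\le d^{b/4}/2$. Then $\|\phi_t\|\le L^{O(1)}$, and \eqref{chain} gives
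\[ |y_i^\#-\phi_t(y_i)|\le2d^{-b/4}y^\#_{i+b}+y_i^\#\,\one[y_i\text{ is not $b$-good}]. \]
By \eqref{area} and \eqref{uncond}, the average of the right side has integral at most $Ce^{-\eta b}$ over $\Lambda_0$. This is less than $d^{-n}r^2$ if $A$ is large. So we may replace $y_i^\#$ by $\phi_t(y_i)$ in both \eqref{condspeed} and \eqref{speed}. Then \eqref{condspeed} follows from \eqref{indep}, Lemma~\ref{equi}(1) and \eqref{speed}.
\end{proof}

The next lemma lets us control a sheet along a whole segment.

\begin{lemma}\label{sup}
For $i\le2L$ and $\ell\le2\sqrt L$, there is a Lipschitz function $\chi:\Gamma\to[0,1]$ which equals $1$ wherever $y_i$ is not $\ell$-good, and which satisfies
\[ \int_{\Lambda_0}\av{\chi+|\nabla\chi|}dA\le Ce^{-\eta\ell}. \]
\end{lemma}

\begin{proof}
Consider the function
\[ \psi=\log(f_t^\ell)^\#(y_i)=\log|(f_t^\ell)'(y_i)|+\log(1+|y_i|^2)-\log(1+|y_{i+\ell}|^2) \]
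on $\Gamma$. By the chain rule, $(f^\ell)'(x_i)$ has degree at most $C\ell D$. So the Laplacian of $\psi$ has total variation at most $C\ell D$. Let $\chi$ be the piecewise affine function of $\psi$ which is $1$ for $\psi\le\log d^{\ell/4}$ and is $0$ for $\psi\ge\log(2d^{\ell/4})$. Integration by parts gives $\int_\Gamma|\nabla\chi|^2\le C\ell D$. By \eqref{uncond}, we have $\int_{\Lambda_0}\av{\one[\chi>0]}dA\le Ce^{-\eta\ell}$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A tree of parameters}

We select parameters along which the critical orbit keeps expanding, in the spirit of Benedicks and Carleson \cite{BC}. For large integers $R,P,Q,\ell_0$, put
\[ \ell_m=R^m\ell_0,\qquad\rho_m=M^{-4\ell_m},\qquad r_m=\rho_m^P. \]
The measure $\mu_t(B_*)$ is bounded below for $t$ near $0$. So by (T2) there is a constant $C_0$ such that
\begin{equation}\label{mass}
\mu_t(B(z_*(0),\rho/10))\ge d\rho^{C_0}\quad\text{whenever $\rho$ is small and }|t|\le\rho^2.
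\end{equation}
We now fix $\eta<1$ so that all the preceding lemmas hold. We choose in turn $R\ge C_0+2$, $P$ and $Q$ so that for all $m$,
\begin{equation}\label{choices}
e^{-\eta\ell_{m+1}}\le\rho_m^{C_0+10},\qquad r_m^\eta\le\rho_{m+2}^{20},\qquad d^{-Q\ell_m/5}\le r_m.
\end{equation}
These conditions do not depend on $\ell_0$. We then take $\ell_0$ sufficiently large. None of these constants depends on $\nu$.

A \emph{node} $S$ of level $m$ consists of a tube
\[ h:\bD(a_S,\rho_m^3)\times B(w,\rho_m)\to V \]
of depth $n_m$, and a holomorphic map $\tau:B(w,\rho_m)\to\bD(a_S,r_m)$, such that
\begin{equation}\label{unit}
h(t,\zeta)-v(t)=(t-\tau(\zeta))\cdot(\text{a nowhere vanishing holomorphic function}).
\end{equation}

For the root, take $a_S=0$ and $w=z_*(0)$. Let $h$ be a high iterate of the branch in (T2), followed by the branch in (T3). By Rouch\'e's theorem, this is a node of level $0$ for some depth $n_0\le CP\ell_0$.

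Let $S$ be a node of level $m$, and put $n_{m+1}=n_m+Q\ell_{m+1}$. Fix an ordered set $\mathcal N_{m+1}$ of at most $\rho_{m+1}^{-3}$ points which is $(\rho_{m+1}/100)$-dense in $\bP^1(\bC)$. A \emph{child} $S'$ of $S$ is given by a point $w'\in\mathcal N_{m+1}$ and a tube
\[ g:\bD(a_S,2\rho_{m+1}^3)\times B(w',\rho_{m+1})\to B(w,\rho_m/2) \]
of depth $Q\ell_{m+1}$ which is $r_{m+1}$-Lipschitz in $\zeta$.

We check that these data define a node of level $m+1$. The map $t\mapsto\tau(g(t,\zeta))$ takes values in $\bD(a_S,r_m)$, and $r_m\le\rho_{m+1}^{20}$. So it has a unique fixed point $\tau'(\zeta)$, which is simple. By Cauchy's estimates, this map is $\frac12$-Lipschitz on $\bD(a_S,r_m)$, and $\tau$ is $\frac14$-Lipschitz on $B(w,\rho_m/2)$. Hence $\tau'$ takes values in $\bD(a_{S'},r_{m+1})$, where $a_{S'}=\tau'(w')\in\bD(a_S,r_m)$. The tube $h'(t,\zeta)=h(t,g(t,\zeta))$ then satisfies \eqref{unit} with $\tau'$ in place of $\tau$.

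For each $w'$ there are at most $d^{Q\ell_{m+1}}$ choices of $g$. So
\begin{equation}\label{nodes}
\#\{\text{nodes of level }m\}\le d^{n_m-n_0}\rho_m^{-6}.
\end{equation}
We stop at the first level $m_*$ with $\ell_{m_*}\ge\log L$, and we call the nodes of that level \emph{leaves}. Since $\ell_{m_*}\le R\log L$, there are $L^{O(1)}$ nodes, and all their tubes satisfy the hypotheses of Lemma~\ref{motion}.

For each node $S$ of level $m$, choose a base point $t_S$ uniformly at random in the annulus $2r_m<|t-a_S|<3r_m$. The choices are independent. An \emph{arc} of level $m$ from $S$ to $S'$ is one of the following:
\begin{itemize}
\item the segment from $t_S$ to $t_{S'}$, where $S$ has level $m$ and $S'$ is a child of $S$;
\item the circle with center $a_S$ based at $t_S$, where $S'=S$ is a leaf and $m=m_*$.
\end{itemize}
Almost surely, the sheets can be continued along all arcs. Let $\gamma$ be an arc of level $m$, let $m'$ be the level of $S'$, and let $\phi\ge0$. Then
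\begin{equation}\label{crofton}
\mathbf E\int_\gamma\phi\,|dt|\le C\int_{\bD(a_{S'},4r_m)}\frac{\phi(t)}{\max(|t-a_{S'}|,r_{m'})}\,dA(t),
\end{equation}
where $\mathbf E$ denotes expectation. This is clear for a circle. For a segment, use polar coordinates around $t_{S'}$ and then average over $t_{S'}$.

\subsection{Monodromy}

Let $t_0$ be the base point of the root. Put $q=d^{-n_0}\rho_0^{C_0}/3$.

\begin{prop}\label{flips}
Let $J=O(\log L)$ and $T=L+J$. There are random involutions $\sigma_1,\dots,\sigma_J$ of the set of sheets above $t_0$ with the following properties. The expected proportion of sheets moved by $\sigma_j$ is at least $q$. If $y'=\sigma_jy\ne y$, then at $t_0$ we have
\[ \dist(y_{j-1},y'_{j-1})\ge M^{-3\sqrt L},\qquad \dist(y_i,y_i')\le d^{-(T-i)/6}\quad(j\le i\le T). \]
\end{prop}

\begin{proof}
Fix $j$. We carry a sheet from the root to a leaf, once around the circle at that leaf, and back to the root.

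\smallskip
\emph{Step 1: exceptional sheets.}
Let $\gamma$ be an arc of level $m$ from $S$ to $S'$. Let $m'$ be the level of $S'$. Let $h'$ be the tube of $S'$, defined over the ball $B(w',\rho_{m'})$, and let $\cU'_t$ be its core. Put $\ell=\ell_{m+2}$, and define a set of integers
\[ I_\gamma=\begin{cases}\{j+n_{m'}\}\cup[T-\ell^3,T]&\text{if $\gamma$ is a segment,}\\ [j+n_{m'},T]&\text{if $\gamma$ is a circle.}\end{cases} \]
In both cases $\#I_\gamma\le\rho_{m+1}^{-1}$. A sheet $y$, continued along $\gamma$, is \emph{exceptional} for $\gamma$ if one of the following holds.
\begin{enumerate}
\item[(E1)] For some $i\in I_\gamma$, we have $\int_\gamma\one[y_j\in\cU'_t]\,y_i^\#\,|dt|>\rho_{m+2}^2$.
\item[(E2)] At $t_{S'}$ (the initial point, if $\gamma$ is a circle), we have $y_j\in\cU'_{t_{S'}}$, and $y_i$ is not $\ell$-good for some $i\in I_\gamma$.
\item[(E3)] The arc $\gamma$ is a segment, and for some $t\in\gamma$ and some $i$ with $j-1\le i<T-\ell^3$, the point $y_i(t)$ is not $\lfloor\sqrt{T-i}\rfloor$-good.
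\end{enumerate}

Apply \eqref{condspeed} to discs centered at $a_{S'}$ with dyadic radii, and use \eqref{crofton}. This shows that the expected average of the integral in (E1) is at most $Cd^{-n_{m'}}r_m^\eta$. For (E2) we use \eqref{condgood}. For (E3) we use Lemma~\ref{sup}, \eqref{crofton} and the inequality $\sup_\gamma\chi\le\chi(t_{S'})+\int_\gamma|\nabla\chi|\,|dt|$. The expected proportion of exceptional sheets is therefore at most
\[ Cd^{-n_{m'}}\rho_{m+1}^{-1}\left(r_m^\eta\rho_{m+2}^{-2}+e^{-\eta\ell}\right)+Cr_{m+1}^{-2}\exp(-\eta\ell^{3/2}/2). \]
By \eqref{choices} and \eqref{nodes}, the sum of these bounds over all arcs of level $m$ is at most $Cd^{-n_0}\rho_m^{C_0+2}$. For the last term, we have used that $\ell^{3/2}$ exceeds any fixed multiple of $\ell$ when $\ell_0$ is large. Hence
\begin{equation}\label{exceptional}
\mathbf E\sum_\gamma\#\{\text{sheets exceptional for }\gamma\}\le qD/4.
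\end{equation}

We record a consequence of (E1), which follows by continuity because $j+n_{m'}\in I_\gamma$.
\begin{enumerate}
\item[$(*)$] Suppose that $y$ is not exceptional for $\gamma$, and that $y_j\in h'(t,B(w',\rho_{m'}/3))$ at some point of $\gamma$. Then $y_j\in\cU'_t$ along all of $\gamma$, and each $y_i$ with $i\in I_\gamma$ travels a distance at most $\rho_{m+2}^2$.
\end{enumerate}

\smallskip
\emph{Step 2: the descent.}
We say that $y$ \emph{sits at} a node $S$ of level $m$ if $y_j(t_S)\in h(t_S,B(w,\rho_m/4))$. We start with the sheets which sit at the root and satisfy $y_{j-1}(t_0)\in W_{t_0}$. The map $W_t\to V$ has degree at least $2$. So by \eqref{mass} and Lemma~\ref{equi}(1), the expected proportion of these sheets is at least $3q$.

For each $m$, choose an independent random number $\vartheta_m$, uniform in $[\rho_m/100,\rho_m/50]$. Suppose that $y$ has reached a node $S$ of level $m<m_*$ and sits there. Put $z=y_{j+n_m}(t_S)$ and $z'=y_{j+n_{m+1}}(t_S)$. We discard $y$ in either of the following cases.
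\begin{enumerate}
\item[(D1)] One of the points $f_{t_S}^{i\ell_{m+1}}(z)$, for $0\le i<Q$, is not $\ell_{m+1}$-good.
\item[(D2)] The distance from $z'$ to some point of $\mathcal N_{m+1}$ is within $e^{-\sqrt L}$ of $\vartheta_{m+1}$.
\end{enumerate}
Otherwise, let $w'$ be the first point of $\mathcal N_{m+1}$ within distance $\vartheta_{m+1}$ of $z'$. By Lemma~\ref{branch} there is a child $S'$, given by $w'$ and a tube $g$ with $g(t_S,z')=z$. It is unique. We discard $y$ if it is exceptional for the segment from $S$ to $S'$. If it is not, we continue it along that segment, and by $(*)$ it sits at $S'$.

By \eqref{condgood}, \eqref{choices} and \eqref{nodes}, the expected proportion lost through (D1) is at most $CQd^{-n_0}\sum_m\rho_m^{C_0+4}$. The expected proportion lost through (D2) is negligible. Together they are at most $q/4$.

\smallskip
\emph{Step 3: the circle.}
Suppose that $y$ reaches a leaf $S$. We discard it if it is exceptional for the circle at $S$. Otherwise, let $y'$ be the sheet obtained by continuing $y$ once around the circle. Write $\delta_i=\dist(y_i,y_i')$ and $b_0=\lfloor\sqrt{T-j+1}\rfloor$. Consider the condition
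\begin{equation}\label{invariant}
\delta_{j-1}\ge M^{-2b_0},\qquad\delta_i\le\rho_{m+2}\,d^{-(T-i)/6}\quad(j\le i\le T).
\end{equation}
We claim that it holds at $t_S$ with $m=m_*$.

Let $\ell=\ell_{m+2}$. For $j+n_m\le i\le T$, we have $\delta_i\le\rho_{m+2}^2$ by $(*)$, and $y_i$ is $\ell$-good. So \eqref{expand} gives $\delta_i\le d^{-\ell/5}\delta_{i+\ell}$ whenever $i+\ell\le T$. Hence $\delta_i\le\rho_{m+2}d^{-(T-i)/5}$ in this range. For $j\le i<j+n_m$ we have $\delta_i\le L^{O(1)}\delta_{j+n_m}$, because $y_j$ and $y_j'$ both lie in the core of $S$. Since $T-j\ge L$ and $n_m=O(\log L)$, the upper bounds in \eqref{invariant} follow.

For the lower bound, note that $y_{j-1}$ is $b_0$-good along all the segments followed by $y$, since (E3) fails. By \eqref{expand}, along these segments we have
\begin{equation}\label{inject}
\dist(f_t(z),f_t(z'))\ge M^{-b_0}\dist(z,z')\quad\text{for } z,z'\in\overline{B(y_{j-1},M^{-2b_0})}.
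\end{equation}

Along the circle, $y_j(t)=h(t,\zeta(t))$ for a path $\zeta$ in $B(w,\rho_m/2)$. Close this path by a geodesic, keeping $t=t_S$. We obtain a loop in $\Lambda_0\times V$, and by \eqref{unit} it winds exactly once around the graph of $v$. Since $y_j$ has stayed in $V$ from the start, $y_{j-1}$ has stayed in $W_t$. By (T1), the lift of our loop under $f$ which starts at $y_{j-1}$ is therefore not closed.

The closing piece of the loop has length at most $d^{-L/7}$. If we had $\delta_{j-1}<M^{-2b_0}$, then by \eqref{inject} this piece would lift to a path from $y'_{j-1}$ to $y_{j-1}$, and the whole lift would be closed. This proves the claim.

\smallskip
\emph{Step 4: the return.}
Let $\gamma$ be the segment of level $m$ followed by $y$, from $S$ to $S'$. Suppose that \eqref{invariant} holds at $t_{S'}$ with $m+1$ in place of $m$, and that $y'$ is not exceptional for $\gamma$. We claim that \eqref{invariant} then holds along all of $\gamma$.

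At $t_{S'}$ we have $\delta_j\le d^{-L/6}$, and $y$ sits at $S'$. So $(*)$ applies to both $y$ and $y'$. With $\ell=\ell_{m+2}$, we get $\delta_i\le3\rho_{m+2}^2$ along $\gamma$ for $T-\ell^3\le i\le T$. We prove the upper bounds in \eqref{invariant} by descending induction on $i$.
\begin{itemize}
\item For $i>T-\ell$, the bound follows from $\delta_i\le3\rho_{m+2}^2$.
\item For $T-\ell^3\le i\le T-\ell$, the point $y_i(t_{S'})$ is $\ell$-good, and both $y_i$ and $y_i'$ stay within $M^{-2\ell}$ of it. So $\delta_i\le d^{-\ell/5}\delta_{i+\ell}$ along $\gamma$, by \eqref{expand}.
\item For $j\le i<T-\ell^3$, put $b=\lfloor\sqrt{T-i}\rfloor$. Then $y_i$ is $b$-good along $\gamma$. Wherever $\delta_i\le M^{-2b}$, we therefore have
\[ \delta_i\le d^{-b/5}\delta_{i+b}\le\rho_{m+2}d^{-(T-i)/6}<M^{-2b}. \]
This applies at $t_{S'}$, and hence along all of $\gamma$ by continuity.
\end{itemize}
Finally, $\delta_j\le d^{-L/6}$ and \eqref{inject} show that $\delta_{j-1}$ never equals $M^{-2b_0}$ on $\gamma$. So the lower bound persists as well.

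\smallskip
\emph{Step 5: counting.}
Suppose that the return has succeeded as far back as a node $S$. Then $y$ is determined by $S$ and by the sheet $y'$ above $t_S$. Indeed, $y_j$ and $y_j'$ are within $d^{-L/6}$ of each other at $t_S$ and at all later base points. Since (D2) fails for $y$, the rule of Step 2 selects the same point $w'$ for $y'$ as for $y$. The tube $g$ is then the only one over $w'$ which sends $y'_{j+n_{m+1}}$ to $y'_{j+n_m}$. So $y'$ determines the successive nodes and the leaf, and we recover $y$ by going backwards around the circle.

It follows that the number of sheets $y$ whose return first fails on a segment $\gamma$ is at most the number of sheets exceptional for $\gamma$. It also follows that $y\mapsto y'$ is injective on the sheets whose return reaches the root. By Step 2 and two applications of \eqref{exceptional}, the expected proportion of these sheets is at least $3q-3q/4$.

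An injective partial map without fixed points splits into paths and cycles. So it contains disjoint pairs $\{y,y'\}$ which cover at least half as many sheets as there are in its domain. Let $\sigma_j$ exchange the members of these pairs.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}\label{sect:cluster}

Apply Proposition~\ref{flips} with $J=\lceil A_0\log L\rceil$, where the constant $A_0$ will be chosen last. All sheets are now evaluated at $t_0$. Define sets of sheets by
\[ \cC_0(y)=\{y\},\qquad\cC_j(y)=\cC_{j-1}(y)\cup\cC_{j-1}(\sigma_jy). \]
For $y'\in\cC_j(y)$ we have
\begin{equation}\label{close}
\dist(y_i,y_i')\le Jd^{-(T-i)/6}\qquad(j\le i\le T).
\end{equation}
Suppose that $\sigma_jy\ne y$. Then $\cC_{j-1}(y)$ and $\cC_{j-1}(\sigma_jy)$ are disjoint, as we see by comparing the $(j-1)$-st iterates of their elements. So
\[ \log_2\#\cC_j(y)\ge1+\tfrac12\log_2\#\cC_{j-1}(y)+\tfrac12\log_2\#\cC_{j-1}(\sigma_jy). \]
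Averaging over $y$ and using induction, we get $\mathbf E\av{\log_2\#\cC_J(y)}\ge qJ$. Since $\#\cC_J(y)\le2^J$, the expected proportion of sheets with $\#\cC_J(y)\ge2^{qJ/2}$ is at least $q/2$.

Let $\ell=\lceil(2/\eta)\log L\rceil$ and $\rho=M^{-4\ell}$. Let $n$ be the largest multiple of $\ell$ with $Ld^{-(L-n)/6}\le\rho^2$. Then $Dd^{-n}\le L^{A_1}$, where $A_1\ge5$ is a constant independent of $A_0$. The distribution of $t_0$ has bounded density and does not depend on $\nu$. So by \eqref{uncond}, the points $y_J,y_{J+\ell},\dots,y_{J+n-\ell}$ are all $\ell$-good for an expected proportion $1-o(1)$ of the sheets.

For such a sheet $y$, Lemma~\ref{branch} gives an inverse branch $h$ of $f_{t_0}^n$ on $B(y_{J+n},2\rho)$ with $h(y_{J+n})=y_J$. By \eqref{close}, every $y'\in\cC_J(y)$ stays within $\rho^2$ of $y$ from time $J$ to time $J+n$. Hence $y_J'\in h(\overline{B(y_{J+n},\rho^2)})$. By Koebe's distortion theorem, there is a radius $\varrho_y\ge M^{-2L}$ with
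\[ h(\overline{B(y_{J+n},\rho^2)})\subset B(y_J,\varrho_y/2),\qquad B(y_J,\varrho_y)\subset h(B(y_{J+n},\rho)). \]
For the other sheets, put $\varrho_y=M^{-2L}$.

Apply Lemma~\ref{energy} to the $D$ distinct points $y_J$ with these radii. Taking expectations and using \eqref{smallenergy}, we obtain
\[ \frac q4\,D\,(2^{qJ/2}-1)\le\mathbf E\,\Pi=O(DL^{A_1}). \]
Neither $q$ nor $A_1$ depends on $A_0$. If $A_0$ is large, this inequality fails as $\nu\to\infty$. This contradiction proves Proposition~\ref{key}. \qed

\subsection{From a curve of small degree to a periodic curve}

We can now prove Theorem~\ref{relation}. For an irreducible curve $Z\subset\bP^1\times\bP^1$ over $\bK$, let $\deg_KZ$ be the degree of the union of its conjugates over $K$. The image of $Z$ under $(f^a,f^b)$ has $\deg_K$ at most $d^{\max(a,b)}\deg_KZ$. By B\'ezout's theorem over the compositum of their fields of definition, a point on two distinct irreducible curves $Z$ and $Z'$ has degree at most
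\begin{equation}\label{bezout}
2\deg_KZ\cdot\deg_KZ'
\end{equation}
over $K$.

Let $x$ be a periodic point of large degree $D$ and of period $n$. Proposition~\ref{key} gives an irreducible curve $Z$ through $(x_a,x_b)$ with $\deg_KZ\le L^A$. It is not the graph of $f^{b-a}$, since $b-a\ge\sqrt L$. So $D\le2L^Ad^{b-a}$ by \eqref{bezout}. Hence there is an integer $H=O(\log L)$, depending only on $D$ and $f$, such that $0\le a\le H$ and $|b-L|\le H$.

Index the cycle of $x$ by $\Z$, and apply this to $x_{3Hm}$ for each $m\in\Z$. We obtain irreducible curves $Z_m$ through points $(x_{a_m},x_{b_m})$, with
\[ \deg_KZ_m\le L^A,\qquad0\le a_m-3Hm\le H,\qquad|b_m-3Hm-L|\le H. \]
We make these choices periodically, so that $Z_{m+n}=Z_m$ and $a_{m+n}-a_m=b_{m+n}-b_m=3Hn$.

The differences $a_{m+1}-a_m$ and $b_{m+1}-b_m$ lie between $0$ and $5H$. So the curve
\[ (f^{a_{m+1}-a_m},f^{b_{m+1}-b_m})(Z_m) \]
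has $\deg_K$ at most $L^{O(1)}$. It shares with $Z_{m+1}$ a point of degree $D>d^{L-1}$, so it equals $Z_{m+1}$ by \eqref{bezout}. After $n$ steps we find that $(f^{3Hn},f^{3Hn})(Z_m)=Z_m$.

Finally, put $s=-a_{-1}\in[0,3H]$, $Z=(f^s,f^s)(Z_{-1})$ and $p=b_{-1}-a_{-1}$. Then $(x,x_p)\in Z$, $\deg_KZ\le L^{O(1)}$ and $|p-L|\le2H$. The curve $Z$ dominates both factors, because $x$ and $x_p$ have degree $D>\deg_KZ$. So $Z$ is a periodic curve, and Theorem~\ref{relation} is proved. \qed

\section{Proof of Theorem~\ref{main} and of its applications}\label{sect:deduce}

\begin{proof}[Proof of Theorem~\ref{main}.]
By Lemma~\ref{finite}, we may ignore the periodic points of bounded degree.

(1) Consider the periodic points whose degree lies in $(d^{L-1},d^L]$, with $L$ large. By Lemma~\ref{curves}, Theorem~\ref{relation} assigns to them only $O((\log L)^2)$ pairs $(Z,p)$. The curve $Z$ is not the graph of $f^p$, since $\deg Z<d^p$. So each pair accounts for at most $2d^p\deg Z\le d^LL^{O(1)}$ points. Each Galois orbit contains more than $d^{L-1}$ points, so there are at most $L^{O(1)}$ orbits. Now sum over $L\le\lceil\log_dD\rceil$. For the second assertion, take $D=d^n+1$.

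(2) Let $x$ have degree $D$ and minimum period $n$, and put $L=\lceil\log_dD\rceil\le n+1$. The curve $Z$ in Theorem~\ref{relation} is the graph of some $f^s$ or its transpose, with $s=O(\log L)$. So $n$ divides one of the positive integers $p-s$ and $p+s$. Hence $n\le L+O(\log L)$, which gives $D\ge d^n/n^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fg}.]
The class of $f$ in the moduli space of rational maps of degree $d$, which is an affine variety over $\Q$, is not algebraic over $F_0$. So one of its coordinates $u\in F$ is transcendental over $F_0$. Complete $u$ to a transcendence basis $u,s_1,\dots,s_r$ of $F/F_0$. Let $k$ be the algebraic closure of $F_0(s_1,\dots,s_r)$ in $\overline F$, and let $K=kF$. Then $K$ is the function field of a curve over $k$, and $f$ is not isotrivial over $K$. The degree of a point over $F$ is at least its degree over $K$, and each Galois orbit over $F$ is a union of Galois orbits over $K$. So the result follows from Theorem~\ref{main}.
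\end{proof}

\begin{proof}[Proof of Corollary~\ref{families}.]
The equation $f_t^n(z)=z$ defines a finite flat scheme over $X$. So its irreducible components correspond to the Galois orbits of its solutions over $\bC(X)$. Apply Theorem~\ref{fg} with $F=\bC(X)$ and $F_0=\bC$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{count}.]
The upper bound is immediate from Theorem~\ref{main}(1). For the lower bound, take the largest $n$ with $d^n+1\le D$. A rational map in characteristic $0$ has finitely many parabolic cycles, and their multiplicities as fixed points of the iterates are bounded. So $f^n$ has $d^n-O(1)$ distinct fixed points, and each of them has degree at most $D$.
\end{proof}

\section{Future directions}\label{sect:future}

We have not proved that the number of irreducible factors of the $n$-th dynatomic polynomial is bounded independently of $n$. We expect this for every map covered by Theorem~\ref{main}. We also expect irreducibility for all large $n$ when $f$ is asymmetric and is not a generalized Latt\`es map. Our method loses a power of $n$ because the energy bound \eqref{smallenergy} allows clusters of polynomial size. It would also be good to have an explicit value for the exponent $C$, which our argument by contradiction does not provide.

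One might ask for the analog of Theorem~\ref{main} for strictly preperiodic points, with $n$ replaced by the length of the orbit. We used periodicity in two essential places: all the iterates of $x$ have the same degree, and the curves $Z_m$ close up after going around the cycle.

Finally, our proof depends on a complex parameter which moves. It says nothing about a single map over a number field, or about function fields of positive characteristic.

\end{document}
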